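# Full rank presentations and the Diophantine problem: deficiency one and single equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garreta, Miasnikov and Ovchinnikov proved that a group with a full rank presentation in a nilpotent variety of class $c\ge2$ has undecidable Diophantine problem exactly when the deficiency is at least 2. We strengthen the undecidability in two directions. In abelian-by-nilpotent groups we obtain it already in deficiency one, under a condition on the Alexander polynomial. In particular, the Diophantine problem in the Baumslag–Solitar group $BS(1,k)$ is undecidable for all $|k|\ge2$, which disproves a conjecture of Garreta, Legarreta, Miasnikov and Ovchinnikov. For the original nilpotent groups of deficiency at least 2, we show that single equations are undecidable if $c\ge4$, pairs of equations are undecidable if $c=3$, and single equations are decidable if $c=2$.

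## 1. Introduction

The *Diophantine problem* $\mathcal D(G)$ asks whether a given finite system of equations with constants has a solution in the group $G$. A relation is *e-definable* if it is a projection of the solution set of such a system. An *e-interpretation* is an interpretation by e-definable relations. If the ring $\mathbb Z$ is e-interpretable in $G$, then $\mathcal D(G)$ is undecidable, by the negative solution of Hilbert's tenth problem.

A finite presentation $\langle A\mid R\rangle$ has *full rank* if its matrix of exponent sums has rank $\min(|A|,|R|)$. Its *deficiency* is $d=|A|-|R|$. Let $\mathcal N_c$ be the variety of nilpotent groups of class at most $c$.

### Previous results

**Systems.** By [GMO1], a group with a full rank presentation in $\mathcal N_c$, $c\ge2$, has undecidable Diophantine problem if and only if $d\ge2$. Combining [GMO2] with the solution of Hilbert's tenth problem for rings of integers [KP, ABHS] gives undecidability for every finitely generated virtually nilpotent group that is not virtually abelian. It also covers finitely generated metabelian groups having a nilpotent quotient that is not virtually abelian; see [GL, CM]. This nilpotent quotient argument cannot apply in deficiency one, where every nilpotent quotient is virtually cyclic.

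For full rank metabelian presentations, [GLMO] proves undecidability for $d\ge2$ and decidability for $d\le0$, and conjectures decidability for $d=1$. The basic example is
$$BS(1,k)=\langle a,t\mid t^{-1}at=a^k\rangle .$$
Decidability for these groups and for lamplighter groups was claimed in [KLM]. A gap was later found in that paper (see [UW, §1.1]), and [KM, §8] treats the problem for $BS(1,k)$ as unsettled.

**Single equations.** In non-abelian free nilpotent groups, single equations are undecidable in class at least 5, and in class at least 3 if the rank is sufficiently large. This is work of Roman'kov, Repin, Burke and Truss; see [R1, DLS]. Single equations are decidable in class 2 when the commutator subgroup has rank one [DLS], but not in all groups of class 2 [R2]. Free nilpotent groups of class 2 and rank at least 3 were left open in [DLS].

### New results

Let $G$ be finitely generated, with $G/G'$ of torsion-free rank one. This holds if $G$ has a full rank presentation of deficiency one in a variety containing $\mathbb Z$. Fix an epimorphism $\chi:G\to\mathbb Z$ with kernel $N$, and an element $t$ with $\chi(t)=1$.

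The space $(N/N')\otimes\mathbb Q$ is a finitely generated $\mathbb Q[t^{\pm1}]$-module on which $t-1$ acts surjectively, so it is finite-dimensional. The *Alexander polynomial* $\Delta_G$ is the characteristic polynomial of $t$ on this space, scaled to be primitive in $\mathbb Z[t]$.

Call a primitive irreducible polynomial $f=a_rt^r+\dots+a_0\in\mathbb Z[t]$, with $r\ge1$ and $a_0a_r\ne0$, **admissible** if some prime divides $a_0a_r$ but not $f(1)$.

**Theorem A.** *Let $G$ be a finitely generated abelian-by-nilpotent group with $G/G'$ of torsion-free rank one. If $\Delta_G$ has an admissible factor, then the ring $\mathbb Z$ is e-interpretable in $G$, and $\mathcal D(G)$ is undecidable.*

**Corollary B.** *The Diophantine problem is undecidable in:*

1. *$BS(1,k)$, for every $|k|\ge2$;*
2. *every finitely generated metabelian group that has infinite cyclic abelianization and is not polycyclic.*

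Thus the conjecture of [GLMO] is false, as is the claim about $BS(1,k)$ in [KLM].

The second theorem has exactly the hypotheses of the undecidability theorem of [GMO1].

**Theorem C.** *Let $G$ have a full rank presentation of deficiency $d\ge2$ in $\mathcal N_c$.*

1. *If $c\ge4$, solvability of a single equation in $G$ is undecidable.*
2. *If $c=3$, solvability of a pair of equations in $G$ is undecidable.*
3. *If $c=2$, a single equation is solvable in $G$ if and only if it is solvable in every finite quotient of $G$. Hence solvability of a single equation is decidable.*

To my knowledge, Theorem C is new even for free nilpotent groups in the following cases: class 3 or 4 with small rank, including rank 2, and class 2 with rank at least 3.

We do not settle deficiency one when $\Delta_G$ has no admissible factor. This leaves the lamplighter groups and the groups $\mathbb Z^2\rtimes\mathbb Z$ with hyperbolic action, among others. Nor do we settle single equations in class 3 and small rank.

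### The idea for $BS(1,2)$

Equations in $BS(1,2)$ can express that $-1$ is a square modulo $2^n-1$, and variants of this statement. For an odd prime $q$, the number $2^q-1$ has a prime factor congruent to 3 modulo 4. On the other hand, a prime modulo which 2 has order divisible by 4 is congruent to 1 modulo 4. This contrast lets us define the powers of 2 *among the exponents*. It also lets us impose congruences on exponents modulo the prime factors of a large Fermat number, where multiplication can be checked.

Divisibility up to powers of a fixed prime was used as a source of undecidability by Denef [De]. Congruence (1) below is a classical tool for Hilbert's tenth problem, and Dong [Do] uses related congruences for $\mathbb Z\wr\mathbb Z$.

## 2. Multiplication from exponential divisibility

Fix an admissible polynomial $f$ of degree $r$ with leading coefficient $a>0$. Fix a prime $p$ dividing $af(0)$ but not $f(1)$, and a root $u$ of $f$. Put
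$$K=\mathbb Q(u),\qquad O=\mathcal O_K[u,u^{-1}],\qquad E(n)=u^n-1\quad(n\in\mathbb Z).$$
Then $O$ is the ring of $S$-integers of $K$, where $S$ consists of the primes at which $u$ is not a unit. Since $u$ is not an algebraic unit, it is not a root of unity.

For a nonzero prime ideal $\mathfrak l$ of $O$, let $\mathrm N\mathfrak l=|O/\mathfrak l|$, and let $o(\mathfrak l)$ be the order of $u$ modulo $\mathfrak l$. For $n\neq0$ and $j\in\mathbb Z$, the geometric series gives
$$E(jn)/E(n)\in O,\qquad E(jn)/E(n)\equiv j\pmod{E(n)}.\tag{1}$$

We use Schinzel's primitive divisor theorem [Sc] in the following form: *there is $n_0\ge1$ such that every $n\ge n_0$ equals $o(\mathfrak l)$ for some $\mathfrak l$.* The theorem is stated in [Sc] for $A^n-B^n$ with $A,B$ coprime algebraic integers. To obtain our form, write $u=A/B$ in a finite extension of $K$ and restrict the primitive prime to $K$.

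Call a relation on $\mathbb Z$ **definable** if it is obtained by conjunction and existential quantification over $\mathbb Z$ from:

- linear equations with integer coefficients and constant terms;
- relations $F_1(u^{x_1},\dots,u^{x_s})\mid F_2(u^{x_1},\dots,u^{x_s})$ in $O$, where $F_1,F_2$ are Laurent polynomials over $O$.

Divisibility of integers is definable, because Schinzel's theorem gives
$$x\mid y\iff E(n_0x)\mid E(n_0y).$$

**Theorem 2.1.** *The relation $z=xy$ is definable.*

### 2.1. Primes of prescribed order

**Lemma 2.2.** *There are integers $e,C\ge1$ and $B>1$, with $p\nmid B$, such that:*

*(i) if $\gcd(n,B)=1$, then no prime of $O$ dividing $E(Cn)$ lies over $p$;*

*(ii) for every rational prime $q\nmid pB$, there is a prime $\mathfrak l$ of $O$ with*
$$q\mid o(\mathfrak l)\mid Cq\qquad\text{and}\qquad \mathrm N\mathfrak l\not\equiv1\pmod{p^e}.$$

*Proof.* Let $u_1,\dots,u_r$ be the roots of $f$. For $n\ge1$ put
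$$D(n)=a^n\prod_i(u_i^n-1)\in\mathbb Z\setminus\{0\}.$$
With normalized absolute values,
$$|O/E(n)O|=|\mathrm N_{K/\mathbb Q}E(n)|\prod_{\mathfrak p\in S}|E(n)|_{\mathfrak p}.$$
For $\mathfrak p\in S$ we have $|E(n)|_{\mathfrak p}=\max(1,|u|_{\mathfrak p})^n$, and the product of these maxima is $a$ by Gauss's lemma. Therefore
$$|O/E(n)O|=|D(n)|.\tag{2}$$

Now regard the $u_i$ as elements of $\overline{\mathbb Q}_p$. Let $w_1,\dots,w_l$ be the roots of absolute value 1. Let $v_1,\dots,v_k$ list the roots of absolute value less than 1 and the inverses of the roots of absolute value greater than 1. Gauss's lemma shows that $\alpha=a\prod_{|u_i|>1}u_i$ is a unit. We have $k\geq1$, since otherwise $a$ and $f(0)$ would both be units. Factor
$$D(n)=P(n)\eta(n),\qquad P(n)=\pm\alpha^n\prod_j(w_j^n-1),\qquad \eta(n)=\prod_i(1-v_i^n),$$
where the sign does not depend on $n$.

Since $D(1)=\pm f(1)$ is a unit, the residue of each $w_j$ has multiplicative order greater than 1. Let $B_0$ be the product of these orders; it is prime to $p$. If $\gcd(n,B_0)=1$, then $P(n)$ and $D(n)$ are $p$-adic units.

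There is a positive integer $c_1\equiv1\pmod{B_0}$ with $\eta(c_1)\ne1$. Indeed, writing $v_I=\prod_{i\in I}v_i$, we have
$$\eta(1+B_0s)-1=\sum_{I\ne\varnothing}(-1)^{|I|}v_I\,(v_I^{B_0})^s .$$
The base $v_I^{B_0}$ for $I=\{1,\dots,k\}$ has strictly smaller absolute value than every other base, so it occurs only once. Geometric sequences with distinct nonzero bases are linearly independent, so the sum cannot vanish for all $s\ge0$.

Choose $e$ with $\eta(c_1)\not\equiv1\pmod{p^e}$. Choose a positive multiple $T$ of $B_0$ such that, for all $i,j$,
$$\alpha^T\equiv w_j^T\equiv1,\qquad v_i^T\equiv0\pmod{p^e}.$$
Modulo $p^e$, the function $P$ has period $T$, and $D(n)\equiv P(n)$ for $n\ge T$. Put $c_2=c_1+T$. Since $P(c_1)$ is a unit, we obtain, modulo $p^e$,
$$D(c_1)\not\equiv D(c_2),\qquad D(c_1q)\equiv D(c_2q)\quad\text{for all }q\ge T.\tag{3}$$

Let $C=c_1c_2$. Let $B$ be $B_0$ times the product of all primes other than $p$ that are at most $\max(3,C,|D(C)|)$. Since $C$ is prime to $B_0$, statement (i) follows from (2). For negative $n$, use that $E(-n)$ and $E(n)$ are associates.

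For (ii), let $q\nmid pB$ be prime, so that $q>\max(3,C,|D(C)|)\geq T$. By (3), some $c\in\{c_1,c_2\}$ satisfies $D(cq)\not\equiv D(c)\pmod{p^e}$. The cyclotomic polynomial $\Phi_q$ is positive on $\mathbb R$, so $D(cq)/D(c)>0$. By (2), this quotient is the norm of the ideal $\Phi_q(u^c)O$. It is not congruent to 1 modulo $p^e$. Hence some prime $\mathfrak l\mid\Phi_q(u^c)$ has $\mathrm N\mathfrak l\not\equiv1\pmod{p^e}$.

We have $o(\mathfrak l)\mid cq$. If $q\nmid o(\mathfrak l)$, then $u^c\equiv1$ and $q\equiv\Phi_q(u^c)\equiv0$ modulo $\mathfrak l$. Thus $\mathfrak l$ lies over $q$ and divides $E(C)$. This gives $q\mid D(C)$, a contradiction. ∎

### 2.2. Divisibility away from $p$

Let $\Phi=\Phi_{p^e}$. Define the relation $\mathcal R(n,w)$ by
$$\gcd(n,B)=1\quad\text{and}\quad\exists y\in O:\ \ E(Cn)\mid\Phi(y)\,E(p^eCw).$$

**Lemma 2.3.** *The relation $\mathcal R$ is definable, and:*

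*(a) if $\mathcal R(n,w)$ holds, then $n\ne0$ and every prime $q\ne p$ dividing $n$ divides $w$;*

*(b) if $n=p^kn'$ with $k\ge 0$, $\gcd(n',B)=1$ and $n'\mid w$, then $\mathcal R(n,w)$ holds.*

*In particular, $\mathcal R(m,1)$ holds exactly when $m=\pm p^k$ for some $k\ge0$.*

*Proof.* The condition $\gcd(n,B)=1$ is equivalent to $\exists j:\ n\mid1+Bj$, and it implies $n\ne0$.

Only the class of $y$ modulo $E(Cn)$ matters. Let $\omega_1,\dots,\omega_r$ be an integral basis of $K$. Introduce integer variables $j_i$ with $Cn\mid j_i$, and put $Y=\sum_i\omega_iE(j_i)$. The ring $\mathcal O_K$ maps onto $O/E(Cn)O$. By (1), the elements $Y/E(Cn)\in O$ therefore represent all classes modulo $E(Cn)$. With $\delta=\deg\Phi$, the required condition becomes
$$E(Cn)^{\delta+1}\ \Big|\ E(Cn)^\delta\,\Phi\!\left(\frac{Y}{E(Cn)}\right)E(p^eCw).$$
Both sides are Laurent polynomials in $u^n,u^w,u^{j_1},\dots,u^{j_r}$. So $\mathcal R$ is definable.

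(a) Let $q\ne p$ divide $n$. Then $q\nmid pB$. The prime $\mathfrak l$ given by Lemma 2.2(ii) divides $E(Cn)$, so it does not lie over $p$. A root of $\Phi$ in $O/\mathfrak l$ would have order $p^e$, which is impossible because $\mathrm N\mathfrak l\not\equiv1\pmod{p^e}$. Hence $\mathfrak l\mid E(p^eCw)$, and $q\mid p^eCw$. Our choice of $B$ ensures $q\nmid C$, so $q\mid w$.

(b) By the Chinese remainder theorem, it suffices to find $y$ modulo each prime power dividing $E(Cn)$. Let $\mathfrak l\mid E(Cn)$; it does not lie over $p$.

If $p^e\mid o(\mathfrak l)$, then $\Phi$ has a simple root modulo $\mathfrak l$. By Hensel's lemma it has a root modulo every power of $\mathfrak l$.

Otherwise $o(\mathfrak l)$ divides $g=p^eCn'$. By (1), $E(p^kg)/E(g)\equiv p^k\not\equiv0\pmod{\mathfrak l}$. Therefore
$$v_{\mathfrak l}(E(Cn))\le v_{\mathfrak l}(E(p^kg))=v_{\mathfrak l}(E(g))\le v_{\mathfrak l}(E(p^eCw)),$$
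and any $y$ works at $\mathfrak l$. ∎

### 2.3. Proof of Theorem 2.1

Write $x\prec h$ if $h$ is odd and divisible by both $2x-1$ and $2x+1$. This relation is definable, and it implies $|h|\ge\max(1,3x^2)$.

Given $x,y,z$, put $(\xi_0,\xi_1,\xi_2,\xi_3)=(1,x,y,z)$. Consider the following conditions on integers $h_0,\dots,h_r,m,n,w_0,\dots,w_3$, where $\theta=1+u^m+\dots+u^{(p-1)m}$.

- **(I)** $x,y,z\prec h_0$ and $h_0\prec h_1\prec\dots\prec h_r$.
- **(II)** $\mathcal R(m,1)$, $\ p^{n_0}\mid m$, and $ph_r+1\mid m-1$.
- **(III)** $pm\mid n$ and $\theta E(pm)\mid E(n)$.
- **(IV)** $pm\mid w_i$ and $\mathcal R(n,w_i-\xi_i)$, for $0\le i\le3$.
- **(V)** $\theta E(pm)^2\mid E(w_0)E(w_3)-E(w_1)E(w_2)$.

All these conditions are definable. We show that they can be satisfied if and only if $z=xy$.

Suppose $m\ne0$ and $pm$ divides $n$ and all the $w_i$. Since $\theta$ divides $E(pm)$, congruence (1) shows that the divisibilities in $O$ in (III) and (V) are respectively equivalent to
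$$\theta\ \Big|\ \frac n{pm},\qquad\qquad \theta\ \Big|\ \frac{w_0w_3-w_1w_2}{(pm)^2}.\tag{4}$$

Suppose next that $m=\pm p^k$, and that $\mathfrak l\mid\theta$ lies over the rational prime $\ell$. Then $\mathfrak l\mid E(Cpm)$, so $\ell\ne p$ by Lemma 2.2(i). Thus $u^m\not\equiv1\pmod{\mathfrak l}$, since otherwise $\theta\equiv p$. It follows that $o(\mathfrak l)=p|m|$. Hence
$$\ell\ne p,\qquad \ell^r\ge\mathrm N\mathfrak l>p|m|.\tag{5}$$

*Assume (I)–(V).* By (II), $m=\pm p^k$ with $k\ge n_0$. Schinzel's theorem supplies a prime $\mathfrak l$ with $o(\mathfrak l)=p|m|$, and this prime divides $\theta$. Let $\ell$ be the rational prime below it. By (4),
$$\ell\mid n,\qquad \ell\mid w_0w_3-w_1w_2.$$
By (IV) and Lemma 2.3(a), $w_i\equiv\xi_i\pmod\ell$. Therefore $\ell\mid z-xy$.

On the other hand, $m\ne1$, so (I), (II) and (5) give
$$\ell^r>p|m|\ge|m-1|\ge|ph_r+1|\ge|h_r|\ge|h_0|^r.$$
Also $|z-xy|\le z^2+\max(x^2,y^2)<|h_0|$. Thus $|z-xy|<\ell$, and $z=xy$.

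*Assume $z=xy$.* Choose the $h_i$ to satisfy (I). Since $ph_r+1$ is prime to $p$, condition (II) holds for infinitely many $m=p^k$. Take one with $pm>B^r$.

Let $n_1=|O/\theta O|$. Then $\theta\mid n_1$, and $\gcd(n_1,pB)=1$ by (5). Put $n=pmn_1$, and choose integers $w_i$ with
$$w_i\equiv0\pmod{pm},\qquad w_i\equiv\xi_i\pmod{n_1}.$$
Lemma 2.3(b) gives (IV). The integer $n_1$ divides $w_0w_3-w_1w_2$ and is prime to $pm$. Hence both divisibilities in (4) hold, which gives (III) and (V). ∎

## 3. Proofs of Theorem A and Corollary B

We use Stroud's theorem that every word has finite width in a finitely generated abelian-by-nilpotent group [Se, Chapter 2]. It makes each term of the derived and lower central series e-definable by one equation.

*Proof of Theorem A.* The quotient $G/G''$ is e-interpretable in $G$ and has the same Alexander polynomial. So we may assume that $G$ is metabelian. Let $f$ be an admissible factor of $\Delta_G$, and use the notation of Section 2. By Theorem 2.1, it suffices to show that the preimage under $\chi$ of every definable relation is e-definable in $G$.

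**Linear equations.** The group $N/G'$ is finite, say of exponent $s$. Thus $N=\{g:g^s\in G'\}$ is e-definable. The equation $k_0+\sum k_i\chi(g_i)=0$ says that $t^{k_0}\prod g_i^{k_i}\in N$.

**Divisibility relations.** Write $G'$ additively. It is a finitely generated, hence Noetherian, $\mathbb Z[G/G']$-module. The submodule
$$J=f(t)G'+\sum_{\tau\in N/G'}(\tau-1)G'$$
is e-definable. Let $M$ be $G'/J$ modulo its $\mathbb Z$-torsion. That torsion has finite exponent, say $k$. So the kernel $\{g\in G':kg\in J\}$ of $G'\to M$ is e-definable.

By Gauss's lemma, $\mathbb Z[t^{\pm1}]/(f)\cong\Lambda:=\mathbb Z[u^{\pm1}]$. Thus $M$ is a finitely generated $\Lambda$-module, and it embeds in the $K$-vector space $M\otimes\mathbb Q$. Conjugation by $g\in G$ acts on $M$ as multiplication by $u^{\chi(g)}$.

Moreover $M\ne0$. Indeed, put $W=(N/N')\otimes\mathbb Q$. The image of $G'$ spans the nonzero space $W/f(t)W$, and the map from $G'$ to this space factors through $M$.

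We have $O=\sum_i\Lambda\omega_i$. Choose an integer $\kappa\ge1$ with $\kappa O\subseteq\Lambda$. Then
$$M_1=\sum_i(\kappa\omega_i)M\subseteq M$$
is a nonzero finitely generated torsion-free $O$-module whose preimage in $G'$ is e-definable. Fix generators $\mu_1,\dots,\mu_h$ of this $O$-module. For $\alpha,\beta\in O$,
$$\alpha\mid\beta\iff\exists\mu_1',\dots,\mu_h'\in M_1:\quad(\kappa\beta)\mu_j=(\kappa\alpha)\mu_j'\ \text{ for all }j.\tag{6}$$
The forward implication is clear. Conversely, the right side gives $\beta M_1\subseteq\alpha M_1$. If $\alpha=0$, then $\beta=0$. Otherwise $\beta/\alpha$ preserves $M_1$, so it is integral over $O$ and lies in $O$.

Let $F$ be a Laurent polynomial over $O$. Then $\kappa F$ has coefficients in $\Lambda$. Multiplication by $\kappa F(u^{\chi(g_1)},\dots,u^{\chi(g_n)})$ on $M$ is therefore induced by a fixed group word: a product of conjugates of powers of the argument by words in $t,g_1,\dots,g_n$. Hence (6) expresses each of the basic divisibility relations by a system of equations in $G$. ∎

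*Proof of Corollary B.* (1) The Alexander polynomial is $t-k$, and a prime dividing $k$ does not divide $1-k$.

(2) Here $N=G'$ is a finitely generated $\mathbb Z[t^{\pm1}]$-module with $(t-1)N=N$. By the determinant trick, it is annihilated by some $h\in\mathbb Z[t^{\pm1}]$ with $h(1)=1$. Every irreducible factor $f$ of $\Delta_G$ divides $h$, so $f(1)=\pm1$.

Suppose no factor is admissible. Then the leading and constant coefficients of $\Delta_G$ are $\pm1$. Let $N_0$ be the $\mathbb Z$-torsion of $N$. Since $\Delta_G$ annihilates $N/N_0$, this quotient is a finitely generated abelian group.

The module $N_0$ is finitely generated over $\mathbb Z[t^{\pm1}]/(k,h)$ for some integer $k\ge1$. This ring is finite, because $h$ is nonzero modulo every prime. So $N_0$ is finite and $G$ is polycyclic, contrary to the hypothesis. Therefore Theorem A applies. ∎

## 4. One equation in class at least four, and two in class three

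Let $G$ be as in Theorem C. Commutators are left-normed, with $[g,h]=g^{-1}h^{-1}gh$.

For $c>4$, the quotient $G/\gamma_5(G)$ has the same presentation in $\mathcal N_4$. By finite width, an equation $w=1$ is solvable in this quotient if and only if $w=w'$ is solvable in $G$. Here $w'$ is a fixed product of five-fold commutators in new variables and their inverses. So it suffices to treat $c=4$ and $c=3$.

By [GMO1, Theorem 4.2], some $d$ of the generators freely generate a free nilpotent subgroup of class $c$ and finite index. The rational Malcev completion of $G$ is therefore free on these generators. Keep two of them, $a$ and $b$, and kill the others. This gives a homomorphism $\pi:G\to\Gamma$, where $\Gamma$ is the rational completion of the free nilpotent group of class $c$ on $a,b$.

Let $v(g)=(x(g),y(g))\in\mathbb Q^2$ be the image of $g$ in $\Gamma/\Gamma'$, with $v(a)=(1,0)$ and $v(b)=(0,1)$. Fix $\kappa\ge1$ with $v(G)\subseteq\kappa^{-1}\mathbb Z^2$. Put $h=[a,b]$. In the basis $[h,a],[h,b]$ of $\gamma_3(\Gamma)/\gamma_4(\Gamma)$,
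$$[g_1,g_2,g_3]\ \longmapsto\ \det\bigl(v(g_1),v(g_2)\bigr)\,v(g_3).\tag{7}$$

Integer solvability is undecidable for systems
$$q_\nu(z_1,\dots,z_n)=0\qquad(\nu=1,\dots,m)\tag{8}$$
of integer polynomials of degree at most 2. We may restrict to systems for which solvability in $\kappa^{-1}\mathbb Z$ implies solvability in $\mathbb Z$. To arrange this, adjoin variables and equations for the successive squares $z^2,z^4,\dots,z^{2^\kappa}$ of each original variable $z$. A rational number $z$ with $z^{2^\kappa}\in\kappa^{-1}\mathbb Z$ is an integer. Throughout, put $z_0=1$.

### Proof of Theorem C(1)

Let $c=4$. Take the following integer bilinear forms in $(x_0,\dots,x_n)$ and $(y_0,\dots,y_n)$:

- the forms $x_iy_0-x_0y_i$;
- for each $\nu$, a form whose value at $(z,z)$ is $q_\nu(z)$.

Write the sum of their squares as
$$Q(x,y)=\sum\lambda_{ijkl}\,x_iy_jx_ky_l .$$
With constants $X_0=a$, $Y_0=b$ and variables $X_i,Y_i$ for $1\le i\le n$, consider the equation
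$$\prod_{i=1}^n[a,X_i,X_i]\ \prod_{i,j,k,l}[X_i,Y_j,X_k,Y_l]^{\lambda_{ijkl}}=1.\tag{9}$$

If $z$ is an integer solution of (8), take $X_i=a^{z_i}$ and $Y_i=b^{z_i}$. The first product is trivial, and the second is $[a,b,a,b]^{Q(z,z)}=1$.

Conversely, take a solution of (9) and map it to $\Gamma$. Put $x_i=x(X_i)$ and $y_i=y(Y_i)$. By (7), the second coordinate of (9) modulo $\gamma_4(\Gamma)$ gives $\sum_i y(X_i)^2=0$. Hence $X_i=a^{x_i}g_i$ in $\Gamma$, where $g_i\equiv h^{s_i}\pmod{\gamma_3(\Gamma)}$ for some $s_i\in\mathbb Q$. It follows that
$$[a,X_i,X_i]=[h,a,a]^{-s_ix_i},$$
$$[X_i,Y_j,X_k,Y_l]=\bigl([h,a,a]^{x(Y_l)}[h,a,b]^{y_l}\bigr)^{x_iy_jx_k}.$$
The elements $[h,a,a]$ and $[h,a,b]$ are linearly independent in $\gamma_4(\Gamma)$. Comparing exponents of $[h,a,b]$ gives $Q(x,y)=0$. Thus $x=y$ is a solution of (8) in $\kappa^{-1}\mathbb Z$. ∎

### Proof of Theorem C(2)

We force equality in the Cauchy–Schwarz inequality. A related device appears in Nesterov's proof that maximizing a cubic form on a sphere is NP-hard [N].

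Let $c=3$. Use variables $S$, $X_{ij}$ for $0\le i,j\le n$, and $Y_1,\dots,Y_n$, and put $Y_0=b$. Let $L_0=x_{00}-1$. For $\nu\ge1$, choose an integer linear form $L_\nu$ in the $x_{ij}$ whose value at $x_{ij}=z_iz_j$ is $q_\nu(z)$.

Let $W_\nu$ be the product of powers of the $X_{ij}$ and $a$ whose exponents are, respectively, the coefficients and the constant term of $L_\nu$. Consider the two equations
$$[S,b,S]=\prod_{i,j}[X_{ij},b,X_{ij}]\ \prod_i[Y_i,b,Y_i]\ \prod_{\nu\ge0}[W_\nu,b,W_\nu],\tag{10}$$
$$\prod_i[S,Y_i,Y_i]\ \prod_{i,j}[S,X_{ij},X_{ij}]=\prod_{i,j}[X_{ij},Y_i,Y_j],\tag{11}$$
where $i,j$ run from $0$ to $n$.

If $z$ is an integer solution of (8), put $s=\sum_{i=0}^nz_i^2$ and take
$$S=a^s,\qquad X_{ij}=a^{z_iz_j},\qquad Y_i=b^{z_i}.$$
Then every $W_\nu$ is trivial. Both sides of (10) equal $[a,b,a]^{s^2}$, and both sides of (11) equal $[a,b,b]^{s^2}$.

Conversely, take a solution. Put $s=x(S)$, $x_{ij}=x(X_{ij})$ and $\eta_i=x(Y_i)$. With Euclidean norms, the first coordinate of (10) under (7) reads
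$$s^2=\|x\|^2+\|\eta\|^2+\sum_{\nu\ge0}L_\nu(x)^2.\tag{12}$$
The right side is at least $x_{00}^2+(x_{00}-1)^2$, so $s\ne0$.

Let $\sigma$ be the shear of $\mathbb Q^2$ that preserves first coordinates, fixes $(0,1)$, and sends $v(S)$ to $(s,0)$. Write
$$\sigma v(X_{ij})=(x_{ij},\xi_{ij}),\qquad \sigma v(Y_i)=(\eta_i,y_i),$$
so that $y_0=1$. Apply (7) and then $\sigma$ to (11). Since $\det\sigma=1$, the second coordinate gives
$$s\bigl(\|y\|^2+\|\xi\|^2\bigr)=\sum_{i,j}(x_{ij}y_i-\xi_{ij}\eta_i)y_j.\tag{13}$$
By Cauchy–Schwarz and (12), the right side has absolute value at most
$$\|y\|\bigl(\|x\|\|y\|+\|\eta\|\|\xi\|\bigr)\le|s|\,\|y\|\sqrt{\|y\|^2+\|\xi\|^2}.$$
Comparison with the left side of (13) forces $\xi=0$. Then
$$|s|\|y\|^2=\Bigl|\sum x_{ij}y_iy_j\Bigr|\le\|x\|\|y\|^2\le|s|\|y\|^2 .$$
So $\|x\|=|s|$, and (12) gives $L_\nu(x)=0$ for all $\nu$. Equality in Cauchy–Schwarz also makes $(x_{ij})$ proportional to $(y_iy_j)$. Since $x_{00}=1=y_0^2$, we get $x_{ij}=y_iy_j$. Therefore $z_i=y_i=x_{0i}\in\kappa^{-1}\mathbb Z$ solves (8). ∎

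## 5. A local–global principle in class two

Let $c=2$. By [GMO1, Theorem 4.2], the rational Malcev completion of $G$ is
$$\mathfrak g=V\oplus\textstyle\bigwedge^2V,\qquad V=\mathbb Q^d.$$
Its group law is $x\cdot y=x+y+\frac12[x,y]$, where $[v,v']=v\wedge v'$ and $\bigwedge^2V$ is central. The natural map $\pi:G\to\mathfrak g$ has finite kernel.

An equation $w=1$ in $n$ variables defines a $\mathbb Q$-variety $Z_w\subseteq\mathfrak g^n$. Let $\mathbb A_f$ be the ring of finite adeles of $\mathbb Q$. We use strong approximation in the following form: rational points are dense in the $\mathbb A_f$-points of affine space and of $\mathrm{Sp}_{2s}$ [PR, Chapter 7].

**Lemma 5.1.** *$Z_w(\mathbb Q)$ is dense in $Z_w(\mathbb A_f)$.*

*Proof.* Assume $Z_w(\mathbb A_f)\neq\varnothing$. Write the variables as $x_i=v_i+z_i$, with $v_i\in V$ and $z_i\in\bigwedge^2V$. The equation has the form
$$\sum_ik_ix_i+\sum_{i<j}a_{ij}\,v_i\wedge v_j+\sum_iv_i\wedge g_i+g_0=0,$$
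where $k_i,a_{ij}\in\mathbb Q$, $g_i\in V$ for $i\geq1$, and $g_0\in\mathfrak g$.

If some $k_i\ne0$, we can solve first for $v_i$ and then for $z_i$ as polynomials in the other variables. Then $Z_w$ is an affine space, and we are done.

Otherwise the $z_i$ are free and $g_0\in\bigwedge^2V$. Put the alternating matrix determined by the $a_{ij}$ in standard form, and translate the variables. The equation becomes
$$\sum_{i=1}^sv_i\wedge v_{s+i}+\sum_{j>2s}v_j\wedge g_j=\gamma,$$
with new rational constants $g_j,\gamma$.

Let $U$ be the span of these $g_j$, and write $V=U\oplus U_1$. The linear map $(v_j)_{j>2s}\mapsto\sum v_j\wedge g_j$ has image $V\wedge U$, which is the kernel of the projection $\bigwedge^2V\to\bigwedge^2U_1$. Choosing a linear section of this map identifies $Z_w$ with the product of an affine space and
$$Z=\Bigl\{(v_i)\in U_1^{2s}:\ \sum_{i=1}^s v_i\wedge v_{s+i}=\gamma_1\Bigr\},$$
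where $\gamma_1$ is the projection of $\gamma$.

The points of $Z$ are the linear maps $U_1^*\to\mathbb Q^{2s}$ that pull the standard symplectic form back to $\gamma_1$. Write $U_1^*=P\oplus P_0$, where $P_0$ is the radical of $\gamma_1$. Since $Z$ has local points, $\dim P\le2s$. Fix a rational symplectic embedding $\iota:P\to\mathbb Q^{2s}$ and a rational Lagrangian subspace $L$ of $\iota(P)^\perp$. Consider the morphism
$$\mathrm{Sp}_{2s}\times\mathrm{Hom}(P_0,L)\to Z,\qquad(\sigma,\psi)\mapsto\sigma\circ(\iota\oplus\psi).\tag{14}$$
It is onto over every field containing $\mathbb Q$. Indeed, by Witt's theorem we can move any point of $Z$ so that it agrees with $\iota$ on $P$. We can then move the isotropic image of $P_0$ into $L$, fixing $\iota(P)$.

A nonempty basic open subset of $Z(\mathbb A_f)$ imposes open conditions at finitely many primes and integrality at all others. Enlarge this finite set so that (14) has integral coefficients outside it. At each prime in the set, lift a point satisfying the given condition through (14). Strong approximation gives a rational pair $(\sigma,\psi)$ close to these lifts and integral elsewhere. Its image lies in the given open set. ∎

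*Proof of Theorem C(3).* We first note two consequences of the group law.

- The set $\pi(G)$ lies in an additive lattice of $\mathfrak g$: take the span of the images of generators and half their brackets.
- If $H\le G$ has finite index, then $\pi(H)$ contains a full additive lattice. Choose $h_1,\dots,h_d\in H$ projecting to a basis of $V$, and take the span of the elements $2\pi(h_i)$ and $[\pi(h_i),\pi(h_j)]$.

Fix a torsion-free normal subgroup $H$ of finite index. Let $G_j$ be the subgroup generated by all $j!$-th powers. It has finite index, it lies in $H$ for large $j$, and $\pi(G_j)$ tends uniformly to 0 in $\mathfrak g(\mathbb A_f)$.

Suppose $w=1$ is solvable in every finite quotient. Choose $g^{(j)}\in G^n$ with $w(g^{(j)})\in G_j$. A lattice has compact closure in $\mathfrak g(\mathbb A_f)$, so a subsequence of $\pi(g^{(j)})$ converges. Its limit $\xi$ lies in $Z_w(\mathbb A_f)$.

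By Lemma 5.1, there is $\xi'\in Z_w(\mathbb Q)$ arbitrarily close to $\xi$. Take $\xi'$ close enough and $j$ large in the subsequence. Each rational element $\pi(g_i^{(j)})^{-1}\cdot\xi'_i$ is then so close to 0 that it lies in a fixed full lattice contained in $\pi(H)$. Thus $\xi'=\pi(g')$ for some $g'\in G^n$ congruent to $g^{(j)}$ modulo $H$. Consequently
$$w(g')\in H\cap\ker\pi=1.$$
So $w=1$ is solvable in $G$. The converse is immediate.

Finally, $G$ is finitely presented and has decidable word problem. Search in parallel for a solution in $G$ and for a finite quotient with no solution. Exactly one search terminates. ∎
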